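\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,scale=0.74]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\T}{\mathsf T}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ind}{\mathbf 1}

\begin{document}

\title[Cube root bounds in every dimension]{Cube root bounds for last passage percolation, directed polymers and Euclidean first passage percolation in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the planar Kardar-Parisi-Zhang scales, $N^{1/3}$ for the energy and $N^{2/3}$ for the path, are upper bounds in every dimension for three families of models. These are last passage percolation on $\Z^d$ with a free endpoint, when the weights are finite sums of exponentials and for almost every external field; directed polymers in bounded Poissonian potentials at every temperature; and Euclidean first passage percolation. For the polymer the bounds hold up to constants, and for the other two models up to a factor $N^{\eps}$. No exact formulae or invariant measures are used. The proofs rest on an identity that expresses the effect of a translation as a signed area, to which only the places where two paths merge or separate contribute.
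\end{abstract}

\maketitle

\section{Introduction}

The theory of Kardar, Parisi and Zhang (KPZ) \cite{KPZ86} predicts that an optimal path or a polymer of length $N$ in a random medium has energy fluctuations of order $N^{\chi}$ and transversal fluctuations of order $N^{\xi}$, where $\chi=2\xi-1$. The exponents should depend only on the dimension $d$, in which we count time as one coordinate. For $d=2$ the predicted values are $\chi=1/3$ and $\xi=2/3$. For $d\ge3$ no values have been derived, and simulations suggest smaller ones.

\vskip 2mm
The planar prediction has been confirmed for models with an algebraic structure. Johansson \cite{J00} treated last passage percolation with geometric and exponential weights through the Robinson-Schensted-Knuth correspondence. The geometric lifting of this correspondence solves the log-gamma polymer of \cite{S12}, see \cite{COSZ14}. Nguyen and Zygouras \cite{NZ} extended the lifting to polygonal arrays and computed joint Laplace transforms of partition functions. They conjectured that the free energy at two points at distance $N^{2/3}$, divided by $N^{1/3}$, is asymptotically described by the Airy process. Convergence to the Airy process has since been proved by Aggarwal and Huang \cite{AH}, and convergence to the directed landscape by Zhang \cite{Zh}. Comparison arguments reach some other weights when the disorder vanishes with $N$ \cite{KQ18,R23}.

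\vskip 2mm
The interest of such computations lies in the belief that the scales they reveal owe nothing to the algebra. Yet when the weights are changed, or a dimension is added, the available bounds on the energy fall back essentially to Kesten's $N^{1/2}$ \cite{K93}. The method of Benjamini, Kalai and Schramm \cite{BKS03} gains a logarithm in the variance. It was adapted to last passage percolation in \cite{G12}, to polymers in \cite{AZ13} and to Euclidean first passage percolation in \cite{BDG20}. The corresponding bound on the path is $\xi\le3/4$ \cite{NP95,HN01,M04b,BL19}. For a planar rotationally invariant model, Basu, Sidoravicius and Sly \cite{BSS} announce a small polynomial gain in the variance. There has been recent progress on the regularity of limit shapes \cite{OAI,JRS}. However, we know of no published bound $\chi<1/2$ at strong disorder for any of the standard models in dimension $d\ge3$.

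\vskip 2mm
In this article we prove
\begin{equation}\label{eq:main}
\chi\le\tfrac13\qquad\text{and}\qquad\xi\le\tfrac23\qquad\text{in every dimension } d\ge2
\end{equation}
for the following models.
\begin{itemize}
\item[1.] \emph{Last passage percolation on $\Z^d$} with a free endpoint, for almost every external field. The weights are finite sums of independent exponential variables, for instance exponential, or gamma with integer shape. See Theorem \ref{thm:lpp}.
\item[2.] \emph{The directed polymer} with Gaussian steps in a bounded local function of a marked Poisson process, at every temperature. Here no logarithms are lost, and the free energy profile is tight in the scaling used in \cite{NZ}. See Theorem \ref{thm:polymer}.
\item[3.] \emph{Euclidean first passage percolation} of Howard and Newman, which is undirected. We also obtain the rate $t^{1/3+\eps}$ in the shape theorem. See Theorem \ref{thm:fpp}.
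\end{itemize}
By \cite{J00}, the exponent $1/3$ cannot be lowered for planar exponential weights. It is not expected to be optimal for $d\ge3$. We prove no lower bounds and identify no limit laws, so the universality of the Airy process is not established here. The exceptional set of fields in the first result could contain the zero field.

\vskip 2mm
Let us describe the mechanism. Suppose that $F$ is an energy, that $F_a$ is the same energy with the endpoints translated by $a$, and that the environment is a Poisson process. Add one point $z$ to the environment and move it along a line in the direction of the translation. The pair $(F(z),F_a(z))$ traces a closed curve, and Mecke's formula gives, for a test function $\phi$,
\begin{equation}\label{eq:identity}
\frac{\dd}{\dd a}\,\E\,\phi(F-F_a)=\E\int_{\text{lines}}\oint\phi'\big(F(z)-F_a(z)\big)\,\dd F_a(z).
\end{equation}
The inner integral is a signed area, weighted by $\phi''$. Where the two paths are apart, the point affects only one of the energies and the curve runs along an axis. Where they have coalesced, it affects both equally and the curve runs along a diagonal. In neither case is any area enclosed. So only the places where the paths merge or separate contribute, and since two geodesics do each at most once, we find that
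\[
F-F_a=O(\sqrt a).
\]
This argument does not use planarity. When $a$ exceeds the transversal fluctuations, $F$ and $F_a$ are essentially independent, and therefore $2\chi\le\xi$. Curvature of the limit shape gives $2\xi\le1+\chi$. The two inequalities together are \eqref{eq:main}. A lattice has no continuous translations, but the growth process attached to the first model has one, namely translation in time.

\vskip 2mm
The closest earlier idea is that of Gu and Quastel \cite{GQ}. They prove that Brownian motion is invariant for the KPZ equation by a Gaussian integration by parts, in which the contribution of two polymer replicas cancels after their first meeting. Formula \eqref{eq:identity} is a Poissonian relative of theirs, used here in models whose invariant measures are unknown. For stationary solvable models, identities relating the variance to the transversal displacement go back to \cite{CG06,BCS06}, see also \cite{BQS11}. The inequality $2\xi\le1+\chi$ is due to Newman and Piza \cite{NP95}. Our control of the means follows the principle of Alexander \cite{A97} that concentration bounds the nonrandom fluctuations. The variational description of the growth process is of a standard type, cf.\ \cite{S99,BCOQ}.

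\vskip 2mm
Sections \ref{sec:lpp}, \ref{sec:polymer} and \ref{sec:fpp} treat the three models in turn and can be read independently. They share the following conventions. An event holds \emph{with overwhelming probability} (w.o.p.) if for every $K$ its complement has probability at most $C_KN^{-K}$, uniformly in the points involved. Polynomially many such events hold simultaneously w.o.p. Constants $C,c>0$ may change from line to line and never depend on $N$. Mecke's formula \cite[Theorem 4.1]{LP} states that $\E\sum_{z\in\Pi}f(z,\Pi)=\int\E f(z,\Pi+\delta_z)\,\mathfrak m(\dd z)$ for a Poisson process $\Pi$ of intensity $\mathfrak m$.

For $p\ge2$ we always take $\phi(b)=(1+b^2)^{p/2}$, so that $|\phi''(b')|\le C\phi(b)^{1-2/p}$ when $b-b'$ is bounded. Suppose that $B_0=0$ and that $m(a)=\E\phi(B_a)$ is absolutely continuous. Applying H\"older's inequality and integrating $(m^{2/p})'$, we see that
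\begin{equation}\label{eq:ode}
|m'(a)|\le C\,\E\big[\phi(B_a)^{1-2/p}Q_a\big]\ \text{ for a.e. }a
\quad\Longrightarrow\quad
\|B_a\|_p^2\le1+C\int_0^a\|Q_s\|_{p/2}\,\dd s .
\end{equation}
Finally, $\|Y-\E Y\|_p\le\|Y-Y'\|_p$ if $Y'$ is an independent copy of $Y$.

\section{Last passage percolation on $\Z^d$}\label{sec:lpp}

\subsection{The shape function and the result}
Let $d\ge2$ and fix $r_1,\dots,r_k>0$. Let $(w_x)_{x\in\Z^d}$ be independent, each distributed as the sum of $k$ independent exponential variables with rates $r_1,\dots,r_k$. For $x\le x'$ coordinatewise, set
\[
\tau(x,x')=\max_{\pi}\sum_{u\in\pi}w_u,\qquad\tau(x)=\tau(0,x),
\]
where $\pi$ runs over the paths from $x$ to $x'$ with steps $e_1,\dots,e_d$. By Martin \cite{M04}, $N^{-1}\tau(\lfloor Nx\rfloor)\to g(x)$ almost surely for each $x\in\R_+^d$. The function $g$ is continuous, homogeneous and superadditive, and $g(e_i)=\E w_0$. For an external field $\theta\in\R^d$, define
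\[
\tau_N^\theta=\max_{x\in\Z_+^d,\ |x|_1=N}\{\tau(x)+\theta\cdot x\},\qquad
\mathsf p(\theta)=\max_{x\in\R_+^d,\ |x|_1=1}\{g(x)+\theta\cdot x\}.
\]
We call $\theta$ \emph{regular} if there are $v\in\R^d$ and $C_0>0$ such that
\begin{equation}\label{eq:regular}
\mathsf p(\theta+h)\le\mathsf p(\theta)+v\cdot h+C_0|h|^2\qquad\text{for all }h\in\R^d.
\end{equation}
The function $\mathsf p$ is convex and Lipschitz. Hence, by Alexandrov's theorem, Lebesgue almost every $\theta$ is regular.

\begin{theorem}\label{thm:lpp}
Let $\theta$ be regular and $\eps>0$. Then w.o.p.
\[
|\tau_N^\theta-N\mathsf p(\theta)|\le N^{1/3+\eps},
\]
and the maximising path stays within distance $N^{2/3+\eps}$ of the line $\R v$. In particular, $\operatorname{Var}\tau_N^\theta\le CN^{2/3+\eps}$.
\end{theorem}

Fix a regular $\theta$ and put $\lambda_i=\mathsf p(\theta)-\theta_i$. If $x\in\R_+^d$ and $|x|_1=1$, then $g(x)+\theta\cdot x\le\mathsf p(\theta+h)-h\cdot x$. Using \eqref{eq:regular} with $h=(x-v)/(2C_0)$, and then homogeneity, we get
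\begin{equation}\label{eq:curv}
g(x)\le\lambda\cdot x-c\,\frac{\big|x-|x|_1v\big|^2}{|x|_1}\qquad\text{for }x\in\R_+^d\setminus\{0\}.
\end{equation}
It follows that $v$ is the maximiser in the definition of $\mathsf p(\theta)$, that $g(v)=\lambda\cdot v$, and that $\lambda_i\ge g(e_i)>0$. Moreover,
\begin{equation}\label{eq:centred}
\tau_N^\theta-N\mathsf p(\theta)=\max_{|x|_1=N}\{\tau(x)-\lambda\cdot x\}.
\end{equation}
We single out the last coordinate and write $x=(y,m)$, $v=(v',v_d)$ and $\lambda=(\lambda',\lambda_d)$. After permuting the coordinates we may assume that $v'\ne0$.

\subsection{The growth process as a first passage problem}
Consider the directed graph with vertices $(y,j)\in\Z^{d-1}\times\{1,\dots,k\}$ and edges
\[
(y,j)\to(y,j+1)\ \text{ of length }0,\qquad
(y,k)\to(y+e_i,1)\ \text{ of length }0,\qquad
(y,k)\to(y,1)\ \text{ of length }1,
\]
where $j<k$ and $i<d$. Let $\mathsf d$ be the resulting directed distance. Each vertex $b=(y,j)$ carries an independent Poisson process on $\R$ of rate $r_b=r_j$, whose points we call \emph{rings}.

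Take vertices $b,b'$ and times $s\le t$. Only finitely many vertices lie on directed paths from $b$ to $b'$. Let $c_1,\dots,c_l$ list their rings during $(s,t]$ in chronological order, $c_i$ being the vertex that rings. Define
\begin{equation}\label{eq:T}
\T(b,s;b',t)=\min_{b_1,\dots,b_l}\Big\{\sum_{i=0}^{l}\mathsf d(b_i,b_{i+1})+\sum_{i=1}^l\ind_{\{b_i=c_i\}}\Big\},\qquad b_0=b,\quad b_{l+1}=b'.
\end{equation}
In words, a traveller pays for the edges crossed and for each ring at the vertex currently occupied. Deleting a ring cannot increase $\T$. For $s\le u\le t$,
\begin{equation}\label{eq:comp}
\T(b,s;b',t)=\min_{b''}\big\{\T(b,s;b'',u)+\T(b'',u;b',t)\big\},
\end{equation}
and we call a minimiser $b''$ \emph{optimal at time $u$}. For $y\in\Z_+^{d-1}$ and $t\ge0$ we abbreviate
\[
\T(y,t)=\T\big((0,1),0;(y,k),t\big).
\]
This is at most the number of rings at $(0,1)$ during $(0,t]$, so $\|\T(y,t)\|_p\le C(1+t)$.

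\begin{lemma}\label{lem:rep}
For $(y,m)\in\Z_+^d$ and $t\ge0$, we have $\P(\tau(y,m)>t)=\P(\T(y,t)\le m)$.
\end{lemma}

\begin{proof}
Regard $w_{(y,m)}$ as the total duration of $k$ consecutive tasks at the site $(y,m)$. The first of them starts when all tasks at the lower neighbours of this site in $\Z_+^d$ are finished. Then $\tau(y,m)$ is the time at which the last of them finishes.

Let $n_{(y,j)}(t)$ be the number of $m\ge0$ for which task $j$ of $(y,m)$ is finished by time $t$. Put $n_{(y,j)}=\infty$ if $y\notin\Z_+^{d-1}$. Since the durations are exponential, $n$ is a Markov chain. The coordinate $n_{b'}$ increases by one at rate $r_{b'}$, provided that $n_{b'}<n_b+\ell$ for every edge $b\to b'$ of length $\ell$.

By \eqref{eq:T}, the process $\T((0,1),0;\,\cdot\,,t)$ has the same initial state. At a ring of $b'$ only its value at $b'$ can change, and it changes by the same rule. So the two processes have the same law.
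\end{proof}

For $z=(y,t)$ we introduce the excess and its mean,
\[
X(z)=\lambda_d\big(\T(y,t)+1\big)+\lambda'\cdot y-t,\qquad e(z)=\E X(z).
\]
Let $\dist(z)$ denote the distance from $z$ to the line spanned by $(v',\lambda\cdot v)$. This line is the image of $\R v$ under the invertible linear map $A(y,m)=(y,\lambda\cdot(y,m))$.

\begin{lemma}\label{lem:mean}
{\rm(i)} If $|z|\le N$, then $e(z)\ge c\,\dist(z)^2/N$. {\rm(ii)} The quantity $\underline e(t)=\min_ye(y,t)$ is $o(t)$ as $t\to\infty$. For $t\ge1$ the minimum is attained at some $|y|\le Ct$.
\end{lemma}

\begin{proof}(i) Put $m_0=\E\T(y,t)+1$ and $x=(y,m_0)$. By \eqref{eq:comp} and $\mathsf d((y,k),(y,1))\le1$, we have $\E\T(Ky,Kt)\le Km_0$ for all integers $K\geq1$. So for $m>m_0$ the probability that $\T(Ky,Kt)\le Km$ is bounded away from zero. Lemma \ref{lem:rep} gives $g(y,m)\ge t$, and by continuity $g(x)\ge t$.

Now $e(z)=\lambda\cdot x-t$ and $|x|_1\le CN$, so \eqref{eq:curv} yields $e(z)\ge c\,|x-|x|_1v|^2/N$. Since $Ax=(y,t+e(z))$ and $e(z)\le CN$, we conclude that
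\[
\dist(z)\le e(z)+C\big|x-|x|_1v\big|\le C\sqrt{Ne(z)}.
\]

(ii) For $m>v_d$, superadditivity gives $g(v',m)>g(v)=\lambda\cdot v$. By Lemma \ref{lem:rep}, $\T(\lfloor sv'\rfloor,s\lambda\cdot v)\le sm$ with probability tending to one as $s\to\infty$. Uniform integrability then gives $e(\lfloor sv'\rfloor,s\lambda\cdot v)\le o(s)$, and $e\ge0$ by (i). The last claim follows from $e(y,t)\ge\lambda'\cdot y-t$ and $e(0,t)\le Ct$.
\end{proof}

\subsection{Moving a ring}
Fix $(y,t)$ and let $\T_a=\T((0,1),a;(y,k),t+a)$. Let $\mathcal A_a$ be the event that some vertex is optimal for $\T_0$ at a time $u$ and for $\T_a$ at a time $u'$, with $|u-u'|\le1$.

\begin{proposition}\label{prop:ring}
For $p\ge2$ there is a $C$, depending only on $p$ and $\max_jr_j$, such that
\[
\|\T_0-\E\T_0\|_p^2\le1+C\int_0^t\P(\mathcal A_a)^{2/p}\,\dd a .
\]
\end{proposition}

\begin{proof}
Let $B_a=\T_0-\T_a$ and $m(a)=\E\phi(B_a)$, and fix $0<a<t$. Only finitely many vertices are involved. Add one ring at a vertex $b$ and a time $u$, and let
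\[
P_b(u)=(\T_0,\T_a)+\big(D_1(b,u),D_2(b,u)\big)
\]
be the new value of the pair. Passage times are integers. Hence, at times $u$ that are not ring times, $D_i(b,u)$ equals $1$ if $b$ is the only optimal vertex at time $u$ for the $i$-th passage time, and equals $0$ otherwise. The step function $u\mapsto P_b(u)$ starts and ends at $(\T_0,\T_a)$. It can jump only at existing rings and at the times $0,a,t,t+a$.

Put $\Phi(P)=\phi(P_1-P_2)$ and, for $P,P'\in\Z^2$,
\[
\alpha(P,P')=\tfrac12\big[\Phi(P_1,P_2')-\Phi(P_1,P_2)+\Phi(P_1',P_2')-\Phi(P_1',P_2)\big].
\]
This function is antisymmetric. It vanishes if $P_2=P_2'$, and it equals $\Phi(P')-\Phi(P)$ if $P_1=P_1'$.

\vskip 1mm
\noindent\textbf{Step 1.} We claim that
\begin{equation}\label{eq:loop}
m'(a)=-\sum_br_b\,\E\sum_u\alpha\big(P_b(u-),P_b(u+)\big),
\end{equation}
where $u$ runs over all the jump times.

As $a$ increases, $B_a$ changes only when $a$ or $t+a$ passes a ring. The effect on $\T_a$ is that of moving this ring backwards across the end of the time window, while $\T_0$ is unchanged. By Mecke's formula, $m$ is absolutely continuous and $m'(a)$ is the part of the right side of \eqref{eq:loop} with $u\in\{a,t+a\}$. The terms with $u\in\{0,t\}$ vanish, because there only $P_1$ changes.

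Applying Mecke's formula once more, the sum over existing rings equals
\[
-\sum_{b,b'}r_br_{b'}\int\dd u\ \E\,\alpha\big(P^{bb'}(u),P^{b'b}(u)\big).
\]
Here $P^{bb'}(u)$ is the value of the pair when a ring at $b$, immediately followed by a ring at $b'$, is inserted at time $u$. The summand is antisymmetric in $(b,b')$, so the sum is zero. This proves \eqref{eq:loop}.

\vskip 1mm
\noindent\textbf{Step 2.} On the four points $(\T_0,\T_a)+\{0,1\}^2$ we can write $\Phi=c_0+c_1D_1+c_2D_2+c_{12}D_1D_2$, where
\[
c_{12}=2\phi(B_a)-\phi(B_a+1)-\phi(B_a-1).
\]
Write $D_i^\pm=D_i(b,u\pm)$. Then
\[
\alpha\big(P_b(u-),P_b(u+)\big)=\Big(c_2+c_{12}\frac{D_1^-+D_1^+}2\Big)(D_2^+-D_2^-).
\]
The increments of $D_2$ and of $D_1D_2$ sum to zero around the loop, so
\begin{equation}\label{eq:area}
\sum_u\alpha\big(P_b(u-),P_b(u+)\big)=\frac{c_{12}}2\sum_u\big(D_1^-D_2^+-D_1^+D_2^-\big).
\end{equation}

\vskip 1mm
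\noindent\textbf{Step 3.} We bound the number of pairs $(b,u)$ that give a nonzero term on the right of \eqref{eq:area}. For such a pair, each of $D_1,D_2$ equals one on at least one side of $u$. Hence $u\in[a,t]$ and $\mathcal A_a$ occurs. Also $D_1\ne D_2$ on at least one side of $u$.

Call a ring time $u\in(a,t)$ \emph{pinned} if all the minimising sequences in \eqref{eq:T}, for both $\T_0$ and $\T_a$, occupy the same vertex at that ring. The vertex that a minimising sequence occupies at a ring is optimal both immediately before and immediately after it. Therefore a ring time that gives a nonzero term is pinned.

Between two pinned times, the minimising sequences of the two problems solve one and the same minimisation problem, so $D_1=D_2$ there. It follows that only four times can contribute: the first and last pinned times, and $a$ and $t$. At each of them at most two vertices contribute, because $D_1(\cdot,u-)$ and $D_1(\cdot,u+)$ each equal one at no more than one vertex.

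Thus $|m'(a)|\le C\,\E[\phi(B_a)^{1-2/p}\ind_{\mathcal A_a}]$. We conclude by \eqref{eq:ode}, since $\T_t$ is an independent copy of $\T_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lpp}}
Curvature is known only in the direction $v$, whereas the argument involves all directions. We therefore allow the error term to grow with the mean excess.

\begin{proposition}\label{prop:conc}
For every $\eps>0$ and $C_1>0$, uniformly in $|z|\le C_1N$, w.o.p.
\begin{equation}\label{eq:conc}
|X(z)-e(z)|\le N^{-\eps}e(z)+N^{1/3+2\eps}.
\end{equation}
\end{proposition}

\begin{proof}
Let $H(\chi)$ be the statement that $|X(z)-e(z)|\le\frac12e(z)+N^\chi$ w.o.p., uniformly in $|z|\le N$. It holds for every $\chi>1$, since $\|X(z)\|_p\le CN$.

Assume $H(\chi)$ and fix $z=(y,t)$. Suppose that $(y_1,j)$ is optimal for $\T_0$ at time $u$, and let $i=\lfloor u\rfloor$. Delete the rings in $(i,i+1]$ and use that $\mathsf d((y_1,1),(y_1,j))=\mathsf d((y_1,j),(y_1,k))=0$. This gives
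\begin{equation}\label{eq:split}
X(z)\ge X(y_1,i)+X'\big(y-y_1,(t-i-1)_+\big)-C,
\end{equation}
where $X'$ is a translate of $X$. There are polynomially many choices of $(y_1,i)$. So $H(\chi)$ implies that, w.o.p., every such choice satisfies $e(y_1,i)\le3e(z)+CN^\chi$. By Lemma \ref{lem:mean}(i),
\[
\dist(y_1,u)\le\mathsf w:=C\sqrt{N(e(z)+N^\chi)}.
\]
In the same way, w.o.p., a vertex $(y_1,j)$ that is optimal for $\T_a$ at time $u'$ satisfies $\dist(y_1,u'-a)\le\mathsf w$. Because $v'\ne0$, we have $\dist(0,a)=ca$ with $c>0$. Hence, for $a\ge C\mathsf w$, the event $\mathcal A_a$ fails w.o.p. Proposition \ref{prop:ring} now gives $\|X(z)-e(z)\|_p\le C_p\sqrt{\mathsf w}$ for every $p$.

By Markov's inequality, for every $\eps>0$, w.o.p.
\[
|X(z)-e(z)|\le N^{\eps}\big((Ne(z))^{1/4}+N^{(1+\chi)/4}\big)\le N^{-\eps}e(z)+N^{(1+5\eps)/3}+N^{(1+\chi)/4+\eps},
\]
where the second step is Young's inequality. Thus $H(\chi')$ holds for every $\chi'>\max\{1/3,(1+\chi)/4\}$. By iteration, $H(\chi)$ holds for every $\chi>1/3$. The last display, with $\chi=1/3+\eps$ and with $N$ replaced by $(1+C_1)N$, gives \eqref{eq:conc}.
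\end{proof}

From now on $\eps$ is small and $\gamma=1/3+2\eps$.

\begin{lemma}\label{lem:doubling}
For large $t$, $\underline e(t)\le Ct^\gamma$.
\end{lemma}

\begin{proof}
Let $y$ attain $\underline e(2t)$, so that $|y|\le Ct$. Splitting at time $t$ by \eqref{eq:comp}, we find a random $0\le y_1\le y$ with
\[
X(y,2t)\ge X(y_1,t)+X'(y-y_1,t)-C.
\]
With positive probability, \eqref{eq:conc} with $N=t$ holds simultaneously for all the variables that can occur here. Therefore
\[
(1+t^{-\eps})\,\underline e(2t)\ge2(1-t^{-\eps})\,\underline e(t)-4t^\gamma,
\qquad\text{and so}\qquad
\frac{\underline e(2t)}{2t}\ge(1-2t^{-\eps})\frac{\underline e(t)}t-2t^{\gamma-1}.
\]
Iterate along $t,2t,4t,\dots$ and use Lemma \ref{lem:mean}(ii). For large $t$ this gives $0\ge\underline e(t)/(2t)-Ct^{\gamma-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lpp}]
For $x=(y,m)$, Lemma \ref{lem:rep} reads
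\begin{equation}\label{eq:transfer}
\P(\tau(x)>t)=\P\big(X(y,t)\le\lambda\cdot x-t+\lambda_d\big).
\end{equation}
By \eqref{eq:conc} and Lemma \ref{lem:mean}(i), we have $X(z)\ge c\dist(z)^2/N-N^\gamma$ w.o.p., for $|z|\le CN$. Take $t=\lambda\cdot x+2N^\gamma$ in \eqref{eq:transfer} and use translation invariance. We get that, w.o.p.,
\begin{equation}\label{eq:upper}
\tau(x,x')\le\lambda\cdot(x'-x)+2N^\gamma\qquad\text{for all }x\le x'\text{ in }[0,CN]^d.
\end{equation}

Next let $\xi=(1+\gamma)/2+\eps$ and fix $K$. Suppose that $|x|_1\le N$ and that $x$ is at distance at least $N^\xi$ from $\R v$. Then $t=\lambda\cdot x-KN^\gamma$ is positive and $\dist(y,t)\ge cN^\xi$. Since $2\xi-1>\gamma$, \eqref{eq:transfer} shows that, w.o.p.,
\begin{equation}\label{eq:off}
\tau(x)\le\lambda\cdot x-KN^\gamma\qquad\text{for all such }x.
\end{equation}

For the lower bound take $t=N\max_i\lambda_i$, and let $y$ attain $\underline e(t)$. By Lemma \ref{lem:doubling} and \eqref{eq:conc}, $X(y,t)\le C_2N^\gamma$ w.o.p. Let $m$ be the largest integer such that $\lambda\cdot(y,m)-t+\lambda_d\le C_2N^\gamma$, and put $x=(y,m)$. Then $\T(y,t)\le m$ w.o.p., and in particular $m\ge0$. Also $t\le\lambda\cdot x\le t+C_2N^\gamma$, so that $N\le|x|_1\le CN$. By Lemma \ref{lem:rep}, w.o.p.,
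\[
\tau(x)>t\ge\lambda\cdot x-C_2N^\gamma .
\]
Let $x_1$ be the point with $|x_1|_1=N$ on the maximising path to $x$. Since $\tau(x)\le\tau(x_1)+\tau(x_1,x)$, the bound \eqref{eq:upper} gives $\tau(x_1)\ge\lambda\cdot x_1-CN^\gamma$. Together with \eqref{eq:centred} and \eqref{eq:upper}, this proves that $|\tau_N^\theta-N\mathsf p(\theta)|\le CN^\gamma$ w.o.p.

The same splitting shows that every point $u$ on the path that attains $\tau_N^\theta$ satisfies $\tau(u)\ge\lambda\cdot u-CN^\gamma$. By \eqref{eq:off} with $K$ large, $u$ lies within $N^\xi$ of $\R v$. As $\eps$ is arbitrary, both claims follow. The variance bound follows because $\|\tau_N^\theta\|_4$ grows at most polynomially.
\end{proof}

\section{The directed polymer}\label{sec:polymer}

\subsection{The model and the result}
Let $D=d-1\ge1$. Let $(\Pi_k)_{k\ge0}$ be independent Poisson processes on $\R^D\times\mathcal S$ with intensity $\dd z\,\nu(\dd s)$, where $\nu$ is a finite measure on a space of marks. The potential at time $k$ is
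\[
V_k(x)=\varphi\Big(\sum_{(z,s)\in\Pi_k}\psi(x-z,s)\Big).
\]
The functions $\psi(\cdot,s):\R^D\to\R^l$ are $C^1$, vanish outside a ball $B(0,R)$, and have uniformly bounded derivatives. The function $\varphi:\R^l\to\R$ is bounded and $C^1$, with bounded gradient. Nothing is assumed about signs, symmetry or the law of the marks.

For $\beta\in\R$ and a standard Gaussian random walk $S$, set
\[
Z_N(y)=\mathrm E\exp\Big(\beta\sum_{k=0}^{N-1}V_k(y+S_{N-k})\Big),\qquad h_N(y)=\log Z_N(y).
\]
This is the point-to-line partition function of the polymer studied for $D=1$ by Bakhtin and Li \cite{BL19}. We write $\mathrm P_y$ and $\mathrm E_y$ for the quenched polymer measure, and $X_k=y+S_{N-k}$.

\begin{theorem}\label{thm:polymer}
For every $D\ge1$ and every $\beta$ there is a constant $\mu$ such that, for all $p\ge2$, $N\ge1$ and $x\in\R^D$,
\[
\|h_N(0)-\mu N\|_p\le CN^{1/3},\qquad
\big(\E\,\mathrm E_0|S_N|^p\big)^{1/p}\le CN^{2/3},\qquad
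\|h_N(x)-h_N(0)\|_p\le C(1+|x|)^{1/2}.
\]
The processes $x\mapsto N^{-1/3}\big(h_N(N^{2/3}x)-\mu N\big)$ are tight in $C(\R^D)$.
\end{theorem}

\subsection{Near encounters of two polymers}
At positive temperature we need a substitute for the fact that geodesics merge only once. Let $\mathsf g$ be the standard Gaussian density. Under $\mathrm P_y$, the sequence $X_N,X_{N-1},\dots,X_0$ is a Markov chain. Its kernel from time $k+1$ to time $k$ is
\[
K_k(x,\dd x')=\frac{\mathsf g(x-x')\,e^{\beta V_k(x')}Z_k(x')}{Z_{k+1}(x)}\,\dd x',
\]
which does not depend on $y$. Fix $y_1,y_2$ at distance $a>0$. Let $\rho_k^i$ be the law of $X_k$ under $\mathrm P_{y_i}$, and set
\[
W_k=\rho_k^1\otimes\rho_k^2-\rho_k^2\otimes\rho_k^1,\qquad
\mathsf n_k=|W_k|\big(\{(x,y):|x-y|\le2R\}\big),\qquad
\pi_a=\frac12\sum_{i=1}^2\mathrm P_{y_i}\Big(|S_N|\ge\frac a2-R\Big).
\]

\begin{lemma}\label{lem:near}
In every environment, $\sum_{k=0}^{N-1}\mathsf n_k\le C\pi_a$.
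\end{lemma}

\begin{proof}
Let $\mathsf v_k$ be the total variation of $W_k$. Since $W_k=W_{k+1}(K_k\otimes K_k)$, we have $\mathsf v_k\le\mathsf v_{k+1}$, and $\mathsf v_N=2$. Let $H$ be the half-space of points closer to $y_1$ than to $y_2$. Then
\[
W_0(H\times H^c)=1-\rho_0^1(H^c)-\rho_0^2(H)\ge1-2\pi_a,
\]
so that $\mathsf v_N-\mathsf v_0\le4\pi_a$. Also $\mathsf n_0\le4\pi_a$. It therefore suffices to prove that
\begin{equation}\label{eq:loss}
\mathsf n_k\le C(\mathsf v_{k+1}-\mathsf v_{k-1})\qquad\text{for }1\le k\le N-1.
\end{equation}

Start two independent chains from $x'',y''$ at time $k+1$. Let $\mathsf A(x'',y'')$ be the probability that they are within $2R$ of each other at time $k$. Let $f_1,f_2$ be their densities at time $k-1$, and put $\mathsf O(x'',y'')=\iint\min(f_1\otimes f_2,\,f_2\otimes f_1)$. By antisymmetry, $W_{k+1}$ is its positive part $W_{k+1}^+$ minus the reflection of that part. Hence
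\[
\mathsf n_k\le2\int\mathsf A\,\dd W_{k+1}^+,\qquad
\mathsf v_{k+1}-\mathsf v_{k-1}\ge2\int\mathsf O\,\dd W_{k+1}^+ .
\]
So \eqref{eq:loss} follows once we show that $\mathsf A\le C\,\mathsf O$.

Denote the positions of the two chains by $x,y$ at time $k$ and by $x',y'$ at time $k-1$. Write $\Delta,\Delta',\Delta''$ for the differences of the three pairs and $c,c',c''$ for their midpoints. Let $F=e^{\beta V_{k-1}}Z_{k-1}$. Up to a normalisation, and up to the factor $e^{\beta V_k(x)+\beta V_k(y)}$, which is bounded above and below, the joint density is
\[
F(x')F(y')\,e^{-|c''-c|^2-|c-c'|^2}\,e^{-|\Delta''-\Delta|^2/4-|\Delta-\Delta'|^2/4}.
\]
Integration over $c$ produces a constant times
\[
e^{-|c'-c''|^2/2}=e^{-|x'-c''|^2/4}\,e^{-|y'-c''|^2/4}\,e^{|\Delta'|^2/8}.
\]
Put $\tilde F=Fe^{-|\,\cdot\,-c''|^2/4}$. Let $\Sigma$ be the sum of $(\int_Q\tilde F)^2$ over the cubes $Q$ of the unit grid. We omit the common normalisation in what follows.

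Integrating over $|\Delta|\le2R$, and then using the Cauchy-Schwarz inequality over the cubes, we get
\[
\mathsf A\le Ce^{-|\Delta''|^2/4+R|\Delta''|}\iint\tilde F(x')\tilde F(y')\,e^{-|\Delta'|^2/8+R|\Delta'|}\le Ce^{-|\Delta''|^2/4+R|\Delta''|}\,\Sigma .
\]
Integrating over all $\Delta$ instead, we see that $f_1(x')f_2(y')$ is at least a constant times $\tilde F(x')\tilde F(y')e^{-|\Delta''-\Delta'|^2/8}$. Restricting to pairs $x',y'$ in the same cube, we obtain
\[
\mathsf O\ge C^{-1}e^{-(|\Delta''|+\sqrt D)^2/8}\,\Sigma .
\]
The ratio of these two bounds is bounded in $\Delta''$.
\end{proof}

\subsection{Moving a point}

\begin{proposition}\label{prop:point}
Let $e$ be a unit vector and $B_a=h_N(0)-h_N(ae)$. For $p\ge2$,
\[
\|B_a\|_p^2\le1+C\int_0^a(\E\pi_s)^{2/p}\,\dd s .
\]
\end{proposition}

\begin{proof}
Write $h^1=h_N(0)$ and $h^2=h_N(ae)$, and let $\partial$ denote differentiation in the position of a Poisson point, in the direction $e$. Moving the endpoint is the same as moving all the points the opposite way. So $\dd h^2/\dd a$ is minus the sum of $\partial h^2$ over all the points. The term of a point of $\Pi_k$ at $z$ is at most $C\rho_k^2(B(z,R))$ in absolute value, and the sum converges absolutely in $L^1$. With $m(a)=\E\phi(B_a)$, Mecke's formula gives
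\[
m'(a)=\sum_{k=0}^{N-1}\E\int\nu(\dd s)\int\dd z\ \phi'\big(h^1(z)-h^2(z)\big)\,\partial h^2(z),
\]
where $h^i(z)$ is the free energy after $(z,s)$ has been added to $\Pi_k$.

Adding this point multiplies $e^{\beta V_k(x)}$ by a factor $1+\eta(x,z)$, which is bounded above and below by positive constants. The function $\eta$ vanishes for $|x-z|>R$, and $|\partial\eta|\le C$. Put
\[
P_i(z)=\int\eta(x,z)\,\rho_k^i(\dd x),\qquad h^i(z,u)=h^i+\log\big(1+uP_i(z)\big),\quad 0\le u\le1,
\]
so that $h^i(z)=h^i(z,1)$. For a line $\ell$ parallel to $e$, let
\[
I(u)=\int_\ell\phi'\big(h^1(z,u)-h^2(z,u)\big)\,\partial h^2(z,u)\,\dd z .
\]
Then $I(0)=0$. Both $P_i$ vanish at the ends of $\ell$, so an integration by parts gives
\[
I'(u)=\int_\ell\phi''\big(h^1(z,u)-h^2(z,u)\big)\,\frac{u\,(P_1\partial P_2-P_2\partial P_1)}{(1+uP_1)(1+uP_2)}\,\dd z .
\]
The area element that appears here is
\[
P_1\partial P_2-P_2\partial P_1=\iint\eta(x,z)\,\partial\eta(y,z)\,W_k(\dd x,\dd y).
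\]
Its absolute value, integrated over $z\in\R^D$, is at most $C\mathsf n_k$. By Lemma \ref{lem:near}, $|m'(a)|\le C\,\E[\phi(B_a)^{1-2/p}\pi_a]$. Since $\pi_a\le1$, the claim follows from \eqref{eq:ode}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:polymer}}
The bound on the increments is Proposition \ref{prop:point} with $\pi_s\le1$. Set
\[
\mathsf s=\|h_N(0)-\E h_N(0)\|_p,\qquad\mathsf x=\big(\E\,\mathrm E_0|S_N|^p\big)^{1/p}.
\]
For $a\ge4R$ we have $\E\pi_a\le\min\{1,(4\mathsf x/a)^p\}$. Hence $\|B_a\|_p^2\le C(1+\mathsf x)$ for every $a$. For fixed $N$, the bounded variable $h_N(y)$ can be approximated uniformly by functions of the points in a large ball around $y$. So $h_N(0)$ and $h_N(ae)$ become independent as $a\to\infty$, and
\begin{equation}\label{eq:sx}
\mathsf s^2\le C(1+\mathsf x).
\end{equation}

For the converse inequality we use shear invariance, as in \cite{BL19}. Tilting the Gaussian walk gives
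\[
\log\mathrm E_0e^{\theta\cdot S_N}=\tfrac12N|\theta|^2+h_N^\theta(0)-h_N(0).
\]
Here $h_N^\theta$ is computed in the environment $V_k(\,\cdot+(N-k)\theta)$, which has the same law as the original one. Taking $\theta=\pm\delta e_i$, we see that $\Lambda_\delta=\log\mathrm E_0e^{\delta|S_N|_\infty}$ satisfies
\[
\|\Lambda_\delta\|_p\le C(1+N\delta^2+\mathsf s).
\]
Also $\mathrm E_0|S_N|^p\le C\delta^{-p}(1+\Lambda_\delta)^p$. The choice $\delta^2=(1+\mathsf s)/N$ yields $\mathsf x\le C\sqrt{N(1+\mathsf s)}$. Combining this with \eqref{eq:sx}, we obtain $\mathsf s\le CN^{1/3}$ and $\mathsf x\le CN^{2/3}$.

Next we claim that, for $p>2D$, $r\ge1$ and all $N$,
\begin{equation}\label{eq:chain}
\Big\|\sup_{|x|\le r}|h_N(x)-h_N(0)|\Big\|_p\le C\sqrt r .
\end{equation}
For the supremum over integer points this follows by dyadic chaining from the increment bound, because the increments of length $2^j$ contribute $C(r/2^j)^{D/p}2^{j/2}$. To pass to real points, note that $h_N(x)+|x-x_0|^2/2$ is convex, since $Z_N$ is a Gaussian convolution. Hence, on the cube $x_0+[-1,1]^D$, the quantity $|h_N-h_N(x_0)|$ exceeds its maximum over the vertices by at most $D$. The maximum of these local oscillations contributes $Cr^{D/p}$. This proves \eqref{eq:chain}.

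It remains to locate the mean. We have
\[
h_{M+N}(0)=h_N'(0)+\log\int e^{h_M(x)}\rho'(\dd x),
\]
where the free energy $h_N'$ and the endpoint law $\rho'$ are built from the last $N$ layers, and so are independent of $h_M$. Jensen's inequality shows that $\E h_N(0)$ is superadditive. Let $\mu=\lim_N\E h_N(0)/N$, so that $\E h_N(0)\le\mu N$. In the other direction, for $\delta=N^{-1/3}$,
\[
\E h_{M+N}(0)\le\E h_M(0)+\E h_N(0)+\E\Lambda_\delta+\E\sup_x\big\{h_M(x)-h_M(0)-\delta|x|_\infty\big\}.
\]
The third term is at most $CN^{1/3}$. So is the fourth, by \eqref{eq:chain} with $r=2^j\delta^{-2}$, summed over $j\geq0$. Iterating with $M=N,2N,\dots$ gives $\mu N\le\E h_N(0)+CN^{1/3}$.

Finally, tightness follows from the one-point bound, from stationarity and from \eqref{eq:chain}. Indeed, for large $N$, the modulus of continuity of the rescaled process at scale $\delta$ on a fixed ball has $L^p$ norm at most $C\delta^{1/2-D/p}$. \qed

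\section{Euclidean first passage percolation}\label{sec:fpp}

\subsection{The model and the result}
Let $\Pi$ be a Poisson process of rate one in $\R^d$, $d\ge2$, and fix $\alpha>1$. The cost of a finite sequence of points $q_0,\dots,q_l$ is $\sum_i|q_{i+1}-q_i|^\alpha$. Let $T(x,y)$ be the least cost of a sequence in $\Pi$ from the point nearest to $x$ to the point nearest to $y$. Howard and Newman \cite{HN97}, \cite[Theorems 2.1 and 2.2]{HN01} proved that minimising sequences, called geodesics, exist and are almost surely unique. They also proved that there is a $\mu\in(0,\infty)$ with $\E T(0,x)/|x|\to\mu$ and that, for each $\eps>0$,
\begin{equation}\label{eq:HN}
\P\big(|T(0,x)-\mu|x||>|x|^{1/2+\eps}\big)\le Ce^{-|x|^c}.
\end{equation}

\begin{theorem}\label{thm:fpp}
Let $d\ge2$, $\alpha>1$ and $\eps>0$. Then w.o.p., for all $|x|,|y|\le N$,
\[
\big|T(x,y)-\mu|x-y|\big|\le N^{1/3+\eps},
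\]
and the geodesic from $x$ to $y$ stays within $N^{2/3+\eps}$ of the segment $[x,y]$. In particular, almost surely for all large $t$,
\[
B\big(0,t/\mu-t^{1/3+\eps}\big)\subset\{x:T(0,x)\le t\}\subset B\big(0,t/\mu+t^{1/3+\eps}\big).
\]
\end{theorem}

\subsection{Auxiliary results}
Put $L=\log N$. W.o.p., every ball of radius $L$ centred in $B(0,N^2)$ contains a point of $\Pi$, and we work on this event. In the region $B(0,N^2/2)$ it has two consequences. First, $T(x,y)\le C(1+|x-y|)L^\alpha$. Second, every edge of a geodesic has length at most $CL$. Indeed, an edge of length $\ell$ can be replaced by two edges of lengths at most $3L$ and $\ell-L$, which is cheaper once $\ell/L$ is large.

Let $H(\chi)$ be the statement that, for each $\eps>0$, w.o.p.
\[
\big|T(x,y)-\mu|x-y|\big|\le N^{\chi+\eps}\qquad\text{for all }|x|,|y|\le N.
\]
By the first consequence above and a union bound, it is enough to check this for each fixed pair of points. Thus \eqref{eq:HN} gives $H(1/2)$.

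\begin{lemma}\label{lem:tube}
Assume $H(\chi)$ with $0<\chi\le1/2$, and let $\mathsf w=N^{(1+\chi)/2+\eps}$ with $\eps$ small. W.o.p., the following holds for all $|x|,|y|\le5N$. If $|q|\le30N$ and $T(x,q)+T(q,y)\le T(x,y)+N^\chi$, then $q$ is within $\mathsf w$ of $[x,y]$. The same bound holds for every point of the geodesic from $x$ to $y$.
\end{lemma}

\begin{proof}
If $q$ is farther than $\mathsf w$ from the segment, then
\[
|x-q|+|q-y|-|x-y|\ge c\,\mathsf w^2/N=cN^{\chi+2\eps},
\]
which contradicts $H(\chi)$. The geodesic cannot leave $B(0,20N)$. Its edges are short, so by $H(\chi)$ the part before its first exit would already cost more than $T(x,y)$.
\end{proof}

Consider now the torus of side $100N$. We identify it with the cube centred at the origin and give it the points of $\Pi$ in that cube. Fix $0<r\le N$. Let $F_a$ be the least cost on the torus of a sequence that starts at $ae_2$, ends at $re_1+ae_2$, and has all its intermediate points in $\Pi$.

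\begin{proposition}\label{prop:fpp}
For $p\ge2$ and $0\le a\le3N$, we have $\|F_0-F_a\|_p^2\le1+CaL^{2\alpha-1}$.
\end{proposition}

\begin{proof}
Let $B_a=F_0-F_a$ and $m(a)=\E\phi(B_a)$. Both costs are bounded, and they are Lipschitz functions of $a$ and of the position of each point. For fixed $a$, distinct self-avoiding sequences almost surely have distinct costs. Let $\partial$ denote differentiation in the position of a point, in the direction $e_2$. By translation invariance, $\dd F_a/\dd a$ is minus the sum of $\partial F_a$ over the points.

Suppose that adding a point $z$ lowers $F_0$ by $D_1(z)\ge0$ and $F_a$ by $D_2(z)\ge0$. Put $B(z)=B_a+D_2(z)-D_1(z)$ and $M=\min(D_1,D_2)$. By Mecke's formula,
\[
m'(a)=-\E\int\phi'(B(z))\,\partial D_2(z)\,\dd z .
\]
The difference $D_2-M=(B(z)-B_a)_+$ is a function of $B(z)$. Its contribution is therefore a total derivative, and vanishes on each circle parallel to $e_2$. We replace $D_2$ by $M$, integrate by parts, and use Mecke's formula in the opposite direction. This gives
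\begin{equation}\label{eq:fppid}
m'(a)=\E\int M\,\phi''(B(z))\,\partial B(z)\,\dd z=\E\Big[\phi''(B_a)\sum_{z\in\Pi}M_z\,\partial_z(F_0-F_a)\Big],
\end{equation}
where $M_z$ is the smaller of the two increases in cost caused by deleting $z$.

Now $M_z=0$ unless $z$ lies on both geodesics, and $\partial_z(F_0-F_a)=0$ if $z$ has the same two neighbours on both. By uniqueness, the common points of the two geodesics form a single subpath. So only the two ends of this subpath contribute to \eqref{eq:fppid}.

Let $\Lambda$ be the length of the longest edge on the two geodesics. Then $M_z\le(2\Lambda)^\alpha$ and $|\partial_z(F_0-F_a)|\le4\alpha\Lambda^{\alpha-1}$. We have $\Lambda\le CN$ always and, as above, $\Lambda\le CL$ w.o.p. The claim follows from \eqref{eq:ode} with $Q_a=\Lambda^{2\alpha-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fpp}}
We show that $H(\chi)$ implies $H(\chi')$ for $\chi'=(1+\chi)/4$, whenever $1/3\le\chi\le1/2$. Starting from $\chi=1/2$ and iterating, we obtain $H(1/3)$. The theorem then follows from Lemma \ref{lem:tube} and the Borel-Cantelli lemma.

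\vskip 1mm
\noindent\textbf{Step 1 (Concentration).} Let $\mathsf w$ be as in Lemma \ref{lem:tube}, and let $a\in\{0,3\mathsf w\}$, $x=ae_2$ and $y=re_1+ae_2$. W.o.p., the planar geodesic from $x$ to $y$ lies in the cube, so $F_a\le T(x,y)+CL^\alpha$. The geodesic for $F_a$ has short edges and, as in Lemma \ref{lem:tube}, cannot leave $B(0,20N)$. It is therefore a path in $\R^d$, and each of its points $q$ satisfies
\[
T(x,q)+T(q,y)\le F_a+CL^\alpha\le T(x,y)+CL^\alpha .
\]
Hence it stays within $\mathsf w$ of $[x,y]$, and $|F_a-T(x,y)|\le CL^\alpha$.

Define $\hat F_a$ like $F_a$, but using only the points within $\mathsf w$ of $[x,y]$. Then $\hat F_a=F_a$ w.o.p., and both are bounded by $N^\alpha$. The variables $\hat F_0$ and $\hat F_{3\mathsf w}$ are independent and have the same law. By Proposition \ref{prop:fpp},
\[
\|\hat F_0-\E\hat F_0\|_p\le C\sqrt{\mathsf w}\,L^{\alpha}\qquad\text{for every }p.
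\]
Write $\mathsf m(r)=\E T(0,re_1)$. The moments of $T(0,re_1)$ grow at most polynomially, so $|\mathsf m(r)-\E\hat F_0|\le CL^\alpha$. Using rotation invariance, we conclude that for each $\eps>0$ and $|x-y|\le N$, w.o.p.,
\begin{equation}\label{eq:fppconc}
\big|T(x,y)-\mathsf m(|x-y|)\big|\le N^{\chi'+\eps}.
\end{equation}

\vskip 1mm
\noindent\textbf{Step 2 (The mean).} Take $N=r$ large. The geodesic from $0$ to $2re_1$ has short edges. Up to errors $CL^{1+\alpha}$, it therefore contains a passage from $0$ to the sphere $\partial B(0,r)$, followed by a passage from $\partial B(2re_1,r)$ to $2re_1$. Apply \eqref{eq:fppconc} to polynomially many points of the two spheres and take expectations. This gives
\[
\mathsf m(2r)\ge2\mathsf m(r)-Cr^{\chi'+\eps}.
\]
Iterating along $r,2r,4r,\dots$, we get $\mathsf m(r)\le\mu r+Cr^{\chi'+\eps}$. Subadditivity gives $\mathsf m(r)\ge\mu r$. Together with \eqref{eq:fppconc}, this is $H(\chi')$. \qed

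\begin{thebibliography}{COSZ14}

\bibitem[AH]{AH} A. Aggarwal, J. Huang, Strong characterization for the Airy line ensemble, arXiv:2308.11908.

\bibitem[A97]{A97} K. S. Alexander, Approximation of subadditive functions and convergence rates in limiting-shape results, Ann. Probab. 25 (1997).

\bibitem[AZ13]{AZ13} K. S. Alexander, N. Zygouras, Subgaussian concentration and rates of convergence in directed polymers, Electron. J. Probab. 18 (2013).

\bibitem[BCOQ]{BCOQ} F. Baccelli, G. Cohen, G. J. Olsder, J.-P. Quadrat, Synchronization and Linearity, Wiley, 1992.

\bibitem[BL19]{BL19} Y. Bakhtin, L. Li, Thermodynamic limit for directed polymers and stationary solutions of the Burgers equation, Comm. Pure Appl. Math. 72 (2019).

\bibitem[BCS06]{BCS06} M. Bal\'azs, E. Cator, T. Sepp\"al\"ainen, Cube root fluctuations for the corner growth model associated to the exclusion process, Electron. J. Probab. 11 (2006).

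\bibitem[BQS11]{BQS11} M. Bal\'azs, J. Quastel, T. Sepp\"al\"ainen, Fluctuation exponent of the KPZ/stochastic Burgers equation, J. Amer. Math. Soc. 24 (2011).

\bibitem[BSS]{BSS} R. Basu, V. Sidoravicius, A. Sly, Rotationally invariant first passage percolation: concentration and scaling relations, arXiv:2312.14143.

\bibitem[BKS03]{BKS03} I. Benjamini, G. Kalai, O. Schramm, First passage percolation has sublinear distance variance, Ann. Probab. 31 (2003).

\bibitem[BDG20]{BDG20} M. Bernstein, M. Damron, T. Greenwood, Sublinear variance in Euclidean first-passage percolation, Stochastic Process. Appl. 130 (2020).

\bibitem[CG06]{CG06} E. Cator, P. Groeneboom, Second class particles and cube root asymptotics for Hammersley's process, Ann. Probab. 34 (2006).

\bibitem[COSZ14]{COSZ14} I. Corwin, N. O'Connell, T. Sepp\"al\"ainen, N. Zygouras, Tropical combinatorics and Whittaker functions, Duke Math. J. 163 (2014).

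\bibitem[G12]{G12} B. T. Graham, Sublinear variance for directed last-passage percolation, J. Theoret. Probab. 25 (2012).

\bibitem[GQ]{GQ} Y. Gu, J. Quastel, Integration by parts and invariant measure for KPZ, arXiv:2409.08465.

\bibitem[HN97]{HN97} C. D. Howard, C. M. Newman, Euclidean models of first-passage percolation, Probab. Theory Related Fields 108 (1997).

\bibitem[HN01]{HN01} C. D. Howard, C. M. Newman, Geodesics and spanning trees for Euclidean first-passage percolation, Ann. Probab. 29 (2001).

\bibitem[JRS]{JRS} C. Janjigian, F. Rassoul-Agha, T. Sepp\"al\"ainen, Differentiability of the shape function in the planar corner growth model, arXiv:2611.33433.

\bibitem[J00]{J00} K. Johansson, Shape fluctuations and random matrices, Comm. Math. Phys. 209 (2000).

\bibitem[KPZ86]{KPZ86} M. Kardar, G. Parisi, Y.-C. Zhang, Dynamic scaling of growing interfaces, Phys. Rev. Lett. 56 (1986).

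\bibitem[K93]{K93} H. Kesten, On the speed of convergence in first-passage percolation, Ann. Appl. Probab. 3 (1993).

\bibitem[KQ18]{KQ18} A. Krishnan, J. Quastel, Tracy-Widom fluctuations for perturbations of the log-gamma polymer in intermediate disorder, Ann. Appl. Probab. 28 (2018).

\bibitem[LP]{LP} G. Last, M. Penrose, Lectures on the Poisson Process, Cambridge University Press, 2017.

\bibitem[Ma04]{M04} J. B. Martin, Limiting shape for directed percolation models, Ann. Probab. 32 (2004).

\bibitem[Me04]{M04b} O. Mejane, Upper bound of a volume exponent for directed polymers in a random environment, Ann. Inst. H. Poincar\'e Probab. Statist. 40 (2004).

\bibitem[NP95]{NP95} C. M. Newman, M. S. T. Piza, Divergence of shape fluctuations in two dimensions, Ann. Probab. 23 (1995).

\bibitem[NZ]{NZ} V.-L. Nguyen, N. Zygouras, Variants of geometric RSK, geometric PNG and the multipoint distribution of the log-gamma polymer, Int. Math. Res. Not. (2017).

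\bibitem[O26]{OAI} OpenAI, Strict convexity and differentiability of the planar exponential first-passage limit shape, preprint, 2026, github.com/openai/math.

\bibitem[R23]{R23} J. Ransford, Universality of directed polymers in the intermediate disorder regime, arXiv:2304.04871.

\bibitem[S99]{S99} T. Sepp\"al\"ainen, Existence of hydrodynamics for the totally asymmetric simple $K$-exclusion process, Ann. Probab. 27 (1999).

\bibitem[S12]{S12} T. Sepp\"al\"ainen, Scaling for a one-dimensional directed polymer with boundary conditions, Ann. Probab. 40 (2012).

\bibitem[Zh]{Zh} X. Zhang, Convergence from the log-gamma polymer to the directed landscape, arXiv:2505.05685.

\end{thebibliography}

\end{document}
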